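\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathsf E}
\renewcommand{\P}{\mathsf P}
\newcommand{\Q}{\mathsf Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\sF}{\mathscr F}
\newcommand{\W}{\mathsf W}
\newcommand{\J}{\mathsf J}
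\newcommand{\K}{\mathbf K}
\newcommand{\bj}{\mathbf j}
\newcommand{\bi}{\mathbf i}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\tp}{\widetilde\varphi}
\newcommand{\ls}{\lesssim}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Well-posedness in law of stochastic heat and KPZ systems with distributional coefficients in the full subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the system
$$
\partial_tu=\tfrac12\Delta u-u+f_0(u)+f_1(u)\nabla u+f_2(u)(\nabla u,\nabla u)+\xi
$$
on a torus of any dimension, where $u$ takes values in $\R^n$ and $f_0,f_1,f_2$ are distributions on $\R^n$. The Gaussian noise $\xi$ gives the linear solution H\"older regularity $h\le1/2$; in dimension one it is space-time white noise. We prove that renormalized approximations converge in law, locally in time, whenever the system is subcritical by scaling, that is, whenever the regularities of $f_0,f_1,f_2$ exceed $1-2/h$, $-1/h$ and $-1$. For white noise this admits drifts of any regularity above $-3$, whereas the results of Athreya, Butkovsky, L\^e and Mytnik (2024) and of Butkovsky and Mytnik (2024) stop at $-3/2$. We also show that, for systems, counterterms are necessary below $-3/2$, and that a drift of regularity $-5/2$ can generate a KPZ nonlinearity. The proof applies Polchinski's flow equation to the Girsanov density. It uses no gradient structure, comparison principle or invariant measure of the nonlinear system.
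\end{abstract}

\tableofcontents

\section{Introduction}

Random forcing acts on a nonlinear parabolic equation in two opposite ways. It permits nonlinearities that are far too irregular for the deterministic theory, and it makes solutions so rough that even polynomial nonlinearities may have to be renormalized. The first effect is the subject of regularization by noise, the second that of singular SPDEs. In this article we treat both at once and ask how irregular the nonlinearity may be. We consider the system
\begin{equation}\label{SPDE}
\partial_tu=\tfrac12\Delta u-u+f_0(u)+f_1(u)\nabla u+f_2(u)(\nabla u,\nabla u)+\xi,\qquad t>0,\ x\in\T^d,
\end{equation}
where $u$ takes values in $\R^n$ and $f_j$ belongs to the Besov space $\cC^{\alpha_j}=\mathcal B^{\alpha_j}_{\infty,\infty}(\R^n)$. The Gaussian noise $\xi$ is such that the linear equation has solutions of every parabolic H\"older exponent below $h$. The basic example is space-time white noise with $d=1$ and $h=1/2$. The term $-u$ is included so that the linear equation has a stationary solution, which serves as our initial condition.

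On a parabolic box of side $\mu$ the solution oscillates by $\mu^h$. The average of the $j$th nonlinear term over this box should thus be of size $\mu^{h\alpha_j+j(h-1)}$, while that of the noise is of size $\mu^{h-2}$. The noise dominates on small scales when
\begin{equation}\label{subcrit}
\alpha_0>1-\frac2h,\qquad \alpha_1>-\frac1h,\qquad \alpha_2>-1.
\end{equation}
For white noise these thresholds are $-3$, $-2$ and $-1$. Our main result, Theorem~\ref{T:main}, says that \eqref{subcrit} is sufficient. After finitely many counterterms are added, smooth approximations of \eqref{SPDE} converge in law up to explosion, and the limit depends continuously on the coefficients. For the reaction--diffusion system with white noise ($f_1=f_2=0$) we find three regimes. No counterterm is needed for $\alpha_0>-3/2$. A correction of the drift suffices for $\alpha_0>-5/2$, see Theorem~\ref{T:drift}. At $-5/2$ the drift starts to produce terms quadratic in $\nabla u$, see Theorem~\ref{T:examples}. The study of very rough drifts therefore leads to the full system \eqref{SPDE}.

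\medskip

For the scalar stochastic heat equation, regularization by noise goes back to Gy\"ongy and Pardoux \cite{GyP}, who treated bounded and integrable drifts. Bounebache and Zambotti \cite{BZ} constructed weak solutions for measure drifts by Dirichlet forms. Athreya, Butkovsky, L\^e and Mytnik \cite{ABLM}, whose work is our starting point, used stochastic sewing to prove strong well-posedness for $\alpha_0>-1$ and for measures, and weak existence for $\alpha_0>-3/2$. Butkovsky and Mytnik \cite{BM} then proved weak uniqueness for $\alpha_0>-3/2$ by generalized couplings. Multiplicative noise is treated for $\alpha_0>-1$ in \cite{DHL}. Uniqueness by noise for nonlinearities that lose derivatives, but need no renormalization, is studied in \cite{BOS,ABOS}. For Brownian SDEs one can go beyond the Young regime if the drift is enhanced by additional data \cite{DD,CC}, and weak uniqueness can hold when pathwise uniqueness fails \cite{HR}.

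When $f_2\ne0$, equation \eqref{SPDE} is a generalized KPZ system. It is covered by regularity structures \cite{Ha,BGHZ} and by the flow approach \cite{Ku,Du,CF}; see \cite{SS} for recent global results. These theories expand the coefficients in Taylor series, and need more and more derivatives of them as $h$ decreases. Energy solutions \cite{GPe} give a theory in law, but rely on an explicit invariant measure. We know of no earlier result in which a system with arbitrary distributional $f_2$ is given a meaning.

A pathwise fixed point argument is unlikely to reach \eqref{subcrit}. For white noise, the potential $f_0'(u)$ of the linearized equation can have infinite variance as soon as $\alpha_0\le-2$, even when $u$ is Gaussian (Remark~\ref{R:end}). We therefore work only with the law. We average the Girsanov density of the regularized equation over the small scales of the Gaussian field, and control the logarithm of the average to a large finite order in the nonlinearity. The Gaussian averaging supplies the derivatives that the coefficients lack.

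Several ingredients are borrowed. The flow equation is due to Polchinski \cite{Po}, and the response field to Martin, Siggia and Rose \cite{MSR}. Our recursion is close to the flow of cumulants of Duch \cite{Du}. Localization operators are a standard tool of the renormalization group \cite{BS}. That a finite order of perturbation theory suffices in a subcritical model goes back to \cite{Ben}. The use of an approximate effective action as a Girsanov drift in the scale parameter comes from \cite{BG,GM}; see also \cite{BBD}. Physicists have long known that a driven periodic potential generates a KPZ term \cite{RS}. The main new points here are the application of this scheme to the density of an SPDE, and a localization lemma with values in functions of $u$ (Lemma~\ref{L:loc}).

We end with comments on optimality and scope. At $\alpha_0=-3$ the first Picard iterate for white noise can already have infinite variance (Remark~\ref{R:end}); we claim nothing at or beyond this endpoint. As is usual for singular SPDEs, a solution means a limit of renormalized approximations. Our results concern its law, are local in time, and are proved for additive noise and the Gaussian initial condition. In these respects they are weaker than \cite{ABLM,BM} in the range covered by those papers. We do not compare our normalization of the counterterms with that of \cite{BGHZ}.

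Section~\ref{S:results} states the results and outlines the argument. Section~\ref{S:main} derives them from two key propositions. Section~\ref{S:tools} develops the tools, and Section~\ref{S:key} proves the two propositions. Estimates on kernels and Gaussian fields are collected in Appendix~\ref{S:app}.

\medskip\noindent\textbf{Convention on constants.}
We write $A\ls B$ for $A\le CB$. Constants may depend on $d,n,h,\delta,\gamma$, the mollifier, an upper bound $T_0$ for the time horizon, and a bound for the norms of the coefficients. They never depend on the scales $\eps,r,\mu,\ell$, on base points, or on $T\le T_0$.

\section{Main results}\label{S:results}

\subsection{Well-posedness in law under the scaling condition}

Let $\T^d=\R^d/\mathbb Z^d$, $\M=\R\times\T^d$ and $\M_T=[0,T]\times\T^d$. For $z=(t,x)$ put $|z|=|t|^{1/2}+|x|$. In the length $|\bj|$ of a space-time multi-index, time derivatives count twice. We identify convolution operators with their kernels, and $\nabla$ is the spatial gradient. Put
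$$
\cL=\partial_t-\tfrac12\Delta+1,\qquad G=\cL^{-1},\qquad \cA=\cL^*\cL=-\partial_t^2+(1-\tfrac12\Delta)^2 .
$$

\begin{assumption}
We fix $d,n\ge1$ and $h\in(0,1/2]$, with $h=1/2$ if $d=1$. Thus $\nu:=(d+2+2h)/4\ge1$. The noise is $\xi=\cL^{1-\nu}\dot W$, where $\dot W$ is an $\R^n$-valued white noise on $\M$.
\end{assumption}

For $d=1$ we have $\nu=1$ and $\xi=\dot W$. The stationary linear solution $X=G\xi$ has independent components with covariance $\cA^{-\nu}$. It is parabolically H\"older continuous of every order below $h$.

We write the nonlinearity as $f(a,p)=\sum_{j=0}^2f_j(a)p^{\otimes j}$, where $a\in\R^n$ and $p\in\R^{n\times d}$. Put
$$
\theta_j=2-h-j(1-h),\qquad\text{that is,}\qquad\theta_0=2-h,\quad\theta_1=1,\quad\theta_2=h .
$$

\begin{definition}
For $\beta>0$, let $\sF_\beta$ be the Banach space of those $f$ for which $f_j\in\cC^{(\beta-\theta_j)/h}$ if $\beta<\theta_j$, and $f_j=0$ otherwise. We write $f^{(l)}\rightharpoonup f$ if the sequence $f^{(l)}$ is bounded in $\sF_\beta$ and converges to $f$ in the sense of tempered distributions.
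\end{definition}

Condition \eqref{subcrit} says exactly that $f\in\sF_\delta$ for all small $\delta>0$. We fix $\delta\in(0,\theta_0)$ such that $k\delta\ne\theta_j$ for all integers $k$ and all $j$. The choice of $\delta$ is part of the renormalization scheme, since it determines which terms are subtracted.

Let $\rho$ be a smooth function on $\R^{1+d}$ of integral one, radial in $x$, with compact support in $\{1<t<2\}$. For $\eps\in(0,1/2]$ let $\rho_\eps(t,x)=\eps^{-d-2}\rho(t/\eps^2,x/\eps)$. Let $\sigma_\eps$ be the variance of one component of $\partial_{x_1}\rho_\eps X(0)$. The operator
$$
\W_\eps=\exp\bigl(\tfrac12\eps^{2h}\Delta_a-\tfrac12\sigma_\eps\Delta_p\bigr)
$$
mollifies the coefficients and Wick orders the gradient. Given a counterterm $c_\eps(f)$, we let $u^{\eps,f}$ be the solution of
\begin{equation}\label{approx}
\cL u=\rho_\eps\bigl[\one_{t\ge0}\,\mathfrak f(\rho_\eps u,\nabla\rho_\eps u)\bigr]+\xi,\qquad u=X\ \text{ for }t\le0,\qquad \mathfrak f=\W_\eps\bigl(f+c_\eps(f)\bigr).
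\end{equation}
Since $\rho_\eps$ introduces a delay, this equation has a unique global solution, obtained step by step in time.

\begin{definition}
For $\gamma\in(0,h)$ let $E_T$ be the closure of the smooth functions in the parabolic H\"older space $C^\gamma(\M_T,\R^n)$. Let $\widehat E_T=E_T\cup\{\infty\}$, with the metric $\|u-u'\|\wedge\bigl((1+\|u\|)^{-1}+(1+\|u'\|)^{-1}\bigr)$, where $\|\infty\|=\infty$. This is a Polish space, and the point $\infty$ represents explosion by time $T$.
\end{definition}

\begin{theorem}\label{T:main}
There exist $\gamma_0\in(0,h)$ and counterterms
$$
c_\eps(f)=\sum_{2\le k<\theta_0/\delta}c^k_\eps(f),
$$
where $c^k_\eps\colon\sF_\delta\to\sF_{k\delta}$ is a homogeneous polynomial of degree $k$ whose values have smooth coefficients, such that the following holds for all $\gamma\in(\gamma_0,h)$, $T>0$ and $f\in\sF_\delta$.
\begin{enumerate}
\item[\rm(i)] There is a probability measure $\cP^T_f$ on $\widehat E_T$, independent of $\rho$, such that the law of $u^{\eps_l,f^{(l)}}$ converges weakly to $\cP_f^T$ whenever $\eps_l\to0$ and $f^{(l)}\rightharpoonup f$. In particular, $f^{(l)}\rightharpoonup f$ implies $\cP^T_{f^{(l)}}\to\cP^T_f$.
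\item[\rm(ii)] There is $\vartheta>0$ such that $\cP^T_f(\{\infty\})\ls T^\vartheta$.
\item[\rm(iii)] Let $\phi\in C_c^\infty((0,T)\times\T^d,\R^n)$, $\psi=\cA^{-\nu}\phi$, and let $v$ be the variance of one component of $X(0)$. Then
\begin{equation}\label{response}
\frac d{d\lambda}\Big|_{\lambda=0}\int_{E_T}e^{i\br{u,\phi}}\,\cP^T_{\lambda f}(du)
=i\,\E e^{i\br{X,\phi}}\int_{\M_T}G^*\phi\cdot(e^{v\Delta_a/2}f)(i\psi,i\nabla\psi)\,dz .
\end{equation}
\end{enumerate}
\end{theorem}

In \eqref{response} we use the entire extension of $e^{v\Delta_a/2}f$. The right-hand side is the value given by the Wick ordered first Picard iterate of \eqref{SPDE}, so the counterterms do not cancel the nonlinearity. They are defined by the explicit recursion \eqref{source}--\eqref{counter}.

The next result concerns ordinary reaction--diffusion systems, with no mollification in space or time. For a bounded Lipschitz $b\colon\R^n\to\R^n$, let $u[b]$ be the mild solution of
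$$
\cL u=b(u)+\xi\quad\text{for }t>0,\qquad u(0)=X(0).
$$

\begin{theorem}\label{T:drift}
Let $\frac32-\frac2h<\alpha<0$. There is a polynomial map $c$ on the space of bounded Lipschitz drifts, without constant or linear part, with the following property. If bounded Lipschitz drifts $b^{(l)}$ are bounded in $\cC^\alpha$ and converge to $b$ as distributions, then $u[b^{(l)}+c(b^{(l)})]$ converges in law in $\widehat E_T$ to $\cP_b^T$, for a suitable fixed $\delta$. If $\alpha>\frac12-\frac1h$, then $c=0$.
\end{theorem}

For white noise the two thresholds are $-5/2$ and $-3/2$. The following example shows what happens at each of them.

\begin{theorem}\label{T:examples}
Let $d=1$, $n=2$ and $b_\omega(a)=\omega^\beta(\cos\omega a_1,\sin\omega a_1)$, so that $b_\omega\to0$ in $\cC^\alpha$ as $\omega\to\infty$ for every $\alpha<-\beta$.
\begin{enumerate}
\item[\rm(i)] If $\beta=3/2$, then $u[b_\omega]$ converges in law to the solution with constant drift $(0,4)$.
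\item[\rm(ii)] If $\beta=5/2$, then there are constants $m_\omega\in\R^2$ such that $u[b_\omega+m_\omega]$ converges in law to the solution of
$$
\cL u^1=\xi^1,\qquad \cL u^2=-16:\!(\partial_xu^1)^2\!:+\,\xi^2,\qquad u(0)=X(0).
$$
\end{enumerate}
\end{theorem}

\begin{remark}\label{R:end}
Let $d=n=1$ and $b(a)=\sum_{l\ge1}8^l\cos(2^la)\in\cC^{-3}$. Expanding $\E\,b(X(z))b(X(z'))$ gives only nonnegative terms. The diagonal ones add up to at least $\frac12\sum_l64^le^{-C4^l|z-z'|}\gtrsim|z-z'|^{-3}$ for $|z-z'|\le1$, which is not locally integrable on $\M$. Thus the variance of $b(X)$, tested against a nonzero nonnegative function, is infinite. Note that $b$ is the derivative of an element of $\cC^{-2}$.
\end{remark}

\subsection{Overview of the proofs of the main results}

\textit{Step 1.} For fixed $\eps$ the law of the solution has a density $Z$ with respect to the law of $X$. Let $X_\mu$ be the part of $X$ that lives on scales larger than $\mu$. We expand $\log\E[Z\,|\,X_\mu]$ in powers of the nonlinearity, and call $S^k_\mu$ the term of order $k$.

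\textit{Step 2.} We choose the counterterms so that each box of side $\mu$ contributes $O(\mu^{k\delta})$ to $S^k_\mu$. There are $\mu^{-d-2}$ boxes. Hence the error made by truncating the expansion at an order $k_*>(d+2)/\delta$ is summable over the scales, uniformly in $\eps$. This is Proposition~\ref{P:action}.

\textit{Step 3.} To prove that bound, we follow a force created at scale $r$ up to a scale $\mu\gg r$. Relative to the noise it grows by the factor $(\mu/r)^{2-h}$. Lemma~\ref{L:loc} shows that, after Gaussian averaging, the force equals a nonlinearity of the form \eqref{SPDE} up to a relative error $(r/\mu)^{2-h}$. We subtract this nonlinearity where necessary. All other terms in the flow do not grow, because $d+h\ge2-h$.

\textit{Step 4.} The bounds are useful only on an event where no $X_\mu$ is unusually large. On this event, Girsanov's theorem in the parameter $\mu$ gives convergence. We never have to estimate $Z$ on the complement. Indeed, we know that $\E Z=1$, and a solution that has not exploded belongs to the good event with high probability.

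\section{Proofs of the main results}\label{S:main}

We work with \emph{graded data} $\mathbf f=(f^k)_{k\ge1}$, where $f^k\in\sF_{k\delta}$. Only finitely many entries are nonzero. The counterterm $c^k$ will be a function of $f^1,\dots,f^{k-1}$, and in \eqref{approx} we take $\mathfrak f=\sum_k\W_\eps(f^k+c^k)$. We prove parts (i) and (ii) of Theorem~\ref{T:main} in this generality. The stated theorem is the case $\mathbf f=(f,0,0,\dots)$. From now on we abbreviate $\rho=\rho_\eps$, and $\rho^*$ is its adjoint.

\medskip\noindent\textbf{The density.}
Replace $\one_{t\ge0}$ in \eqref{approx} by $\one_{[0,T]}$ and call the solution $u^\eps$. This does not change it on $\M_T$. Put
$$
\J u=(\ph,\tp):=\bigl(\rho u,\ \rho^*\cA^{\nu-1}\cL u\bigr),\qquad \mathfrak F=\one_{[0,T]}\,\mathfrak f(\ph,\nabla\ph).
$$
The law of $u^\eps$ has the density
\begin{equation}\label{density}
Z(u)=\exp\Bigl(\br{\tp,\mathfrak F}-\tfrac12\br{\mathfrak F,\rho^*\rho\,\cA^{\nu-1}\mathfrak F}\Bigr)
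\end{equation}
with respect to the law of $X$. To see this, take $u=X=\cL^{-\nu}\dot W$ and $\mathfrak h=\cL^{\nu-1}\rho\,\mathfrak F$. Then $\mathfrak h(t)$ is determined by the noise up to time $(t-\eps^2)\wedge T$, and $Z=\exp(\int\mathfrak h\,dW-\frac12\|\mathfrak h\|_{L_2}^2)$ by the stochastic Fubini theorem. Successive conditioning gives $\E Z=1$. Under $Z\P$ the field $X$ solves the equation with the white noise $\dot W-\mathfrak h$, which proves the claim.

\medskip\noindent\textbf{Decomposition into scales.}
For $s\ge0$ put
$$
\mathsf C^{<s}=\frac1{\Gamma(\nu)}\int_0^{s^4}\tau^{\nu-1}e^{-\tau\cA}\,d\tau,\qquad \Lambda_s=1-\cA^{\nu}\mathsf C^{<s}.
$$
Let $(X^{>s})_{s\ge0}$ be the Gaussian martingale, run in the direction of decreasing $s$, with covariance $\cA^{-\nu}\Lambda_s$ and $X^{>0}=X$. For $\mu\ge\eps$ put
$$
\bar\mu=\mu-\eps,\qquad X_\mu=X^{>\bar\mu},\qquad \dot{\mathsf C}_\mu=\mu\partial_\mu\mathsf C^{<\bar\mu}.
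$$
Thus $X_\eps=X$. With $(\ph,\tp)=\J u$, we measure the size of $u$ at scale $\mu$ by
$$
|u|_\mu=\sup_{z=(t,x)}\frac1{1+|t|}\Bigl(\sum_{1\le|\bj|\le2}\mu^{|\bj|-h}|\partial^{\bj}\ph(z)|+\mu^{d+h}|\tp(z)|\Bigr),\qquad\br u_\mu=1+|u|_\mu .
$$
This seminorm increases with $\mu$. We also put $\|u\|_*=\sup_{i\in\mathbb Z}(1+|i|)^{-1}\|u\|_{C^\gamma([i,i+1]\times\T^d)}$.

Let $Z_\lambda$ be \eqref{density} with $\mathfrak f$ replaced by $\sum_k\lambda^k\W_\eps(f^k+c^k)$. Define $S_\mu^k$ by the identity of formal power series
$$
\exp\Bigl(\sum_{k\ge1}\lambda^kS^k_\mu(u)\Bigr)=\E\,Z_\lambda(u+X-X_\mu),
$$
and put $U^k_\mu=\dot{\mathsf C}_\mu DS^k_\mu$ and $R^{k,k'}_\mu=\br{DS^k_\mu,\dot{\mathsf C}_\mu DS^{k'}_\mu}$. Fix an integer $k_*\ge(d+3)/\delta$ and let
$$
S_\mu=\sum_{k\le k_*}S^k_\mu,\qquad U_\mu=\sum_{k\le k_*}U_\mu^k,\qquad R_\mu=\frac12\sum_{k,k'\le k_*<k+k'}R^{k,k'}_\mu .
$$
The polynomial $\log Z_\lambda$ has degree less than $2\theta_0/\delta<k_*$. Comparing coefficients in the heat equation for $\E Z_\lambda(u+X-X_\mu)$, we therefore get
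\begin{equation}\label{polch}
\mu\partial_\mu S_\mu=\tfrac12\operatorname{Tr}(\dot{\mathsf C}_\mu D^2S_\mu)+\tfrac12\br{DS_\mu,\dot{\mathsf C}_\mu DS_\mu}-R_\mu,\qquad S_\eps=\log Z .
\end{equation}

\begin{proposition}[Effective action]\label{P:action}
One can choose $c^1=0$ and $c^k=c_\eps^k(f^1,\dots,f^{k-1})\in\sF_{k\delta}$, independent of $T$ and with coefficients in $C_b^\infty$, as follows. The map $c^k_\eps$ is a polynomial, is homogeneous of degree $k$ when $f^l$ is given degree $l$, and commutes with translations in $a$. Moreover:
\begin{enumerate}
\item[\rm(i)] We have $\|\mathfrak f_j\|_\infty\ls\eps^{\delta-\theta_j}$. There is $q=q(d,h,\delta)\ge1$ such that for $\eps\le\mu\le1$ and $k,k'\le k_*$
\begin{align*}
|S^k_\mu(u)|&\ls T^{h/2}\mu^{k\delta-d-2}\br u_\mu^q,\\
|R^{k,k'}_\mu(u)|&\ls T^{h/2}\mu^{(k+k')\delta-d-2}\br u_\mu^q,\\
\|U^k_\mu(u)\|_{C^h(\M)}+|U^k_\mu(u)|_\mu&\ls(1\wedge T\mu^{-2})^{h/2}\mu^{k\delta}\br u_\mu^q .
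\end{align*}
\item[\rm(ii)] If $\eps\to0$ along a sequence and the data converge in the sense of $\rightharpoonup$, then $S_\mu(X_\mu)$ converges in probability for every fixed $\mu\in(0,1]$. The limit is determined by the limiting data and does not depend on $\rho$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Counterterms of a drift]\label{P:counter}
These counterterms have the following properties.
\begin{enumerate}
\item[\rm(i)] If $f^l_1=0$ for all $l<k$, then $c^k_1=0$. If $n=2$ and the data depend only on $(a_1,p_1)$ and take values in $\R e_2$, then all $c^k$ vanish.
\item[\rm(ii)] Let $\ell\in[\eps,1]$. Suppose that for all $l<k$ the function $f^l+c^l$ does not depend on $p$ and $\|f^l+c^l\|_\infty\ls\ell^{l\delta-\theta_0}$. Then $\|c^k_j\|_\infty\ls\ell^{k\delta-\theta_j}$. If in addition $\ell=1$ and the data do not depend on $\eps$, then $c^k$ converges pointwise as $\eps\to0$.
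\item[\rm(iii)] In the setting of Theorem~\ref{T:examples}, let $f^1=b_\omega$ and $2\delta<\theta_j$. As $\eps\to0$, the mean over $a$ of $-c^2_j(a)p^{\otimes j}$ converges to
$$
(4+o(1))\,\omega^{2\beta-3}e_2\quad\text{if }j=0,\qquad -(16+o(1))\,\omega^{2\beta-5}p_1^2\,e_2\quad\text{if }j=2,
$$
where $o(1)\to0$ as $\omega\to\infty$.
\end{enumerate}
\end{proposition}

Both propositions are proved in Section~\ref{S:key}.

\begin{proof}[Proof of Theorem~\ref{T:main}(i)]
Let $\gamma_0=h-\min(h/2,\delta/(4q))$ and $\kappa=h-\gamma$. Then $q\kappa\le\delta/4\le1/2$. For $\Theta\ge2$ put
$$
\cG_\mu=\bigl\{r^\kappa\br{X_r}_r<\Theta\ \text{ for all }r\in[\mu,1]\bigr\}.
$$
Let $\Psi\colon E_T\to[-1,1]$ be $1$-Lipschitz and supported in the ball of radius $A$. We show that $\E\Psi(u^\eps)=\E[\Psi(X)Z(X)]$ converges uniformly in such $\Psi$, for every $A$. Up to an additive constant, every $1$-Lipschitz function on $\widehat E_T$ is within $1/A$ of such a $\Psi$. It will follow that the laws form a Cauchy sequence in the bounded Lipschitz metric on $\widehat E_T$, and hence converge.

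\textit{Step 1.} We claim that
\begin{equation}\label{bad}
\lim_{\Theta\to\infty}\sup_\eps\E\bigl[Z(X)\,\one_{\|X\|_{E_T}\le A}\,\one_{\cG_\eps^c}\bigr]=0 .
\end{equation}
The process $\Xi_r=X_r-\Lambda_{\bar r}X$ is uncorrelated with $X$, hence independent of it. So it has the same law under $Z\P$ as under $\P$. By Lemma~\ref{L:kernels}(iii), $\sup_rr^\kappa|X_r-\Xi_r|_r\ls\|X\|_*$. Together with Lemma~\ref{L:gauss}, this shows that $\sup_rr^\kappa\br{\Xi_r}_r$ is tight, uniformly in $\eps$. Under $Z\P$ the field $X$ has the law of $u^\eps$. By the same inequality, it remains to show that $\|u^\eps\|_*$ is tight on the event $\{\|u^\eps\|_{E_T}\le A\}$.

Couple $u^\eps$ and $X$ through their noise, and put $A'=1+A+\|X\|_*$. The difference $u^\eps-X$ vanishes for $t\le0$ and has norm $\ls A'$ in $E_T$. For $t>T$ it solves the linear equation with a source supported in $[T,T+2\eps^2]$. By the bound on $\mathfrak f_j$, this source is $\ls\eps^{\delta+h-2}(\eps^{-\kappa}A')^2$. A source of size $1$ acting for a time $2\eps^2$ contributes $O(\eps^{2-\gamma})$ to the $C^\gamma$ norm. Hence $\|u^\eps\|_*\ls A'+\eps^{\delta-\kappa}A'^2$, which proves \eqref{bad}.

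\textit{Step 2.} Let $\mathcal E_\mu$ be the stochastic exponential of the martingale $\int_\mu^1\one_{\cG_r}DS_r(X_r)[dX_r]$, run from $r=1$ down to $r=\mu$. For fixed $\eps$ its quadratic variation is bounded, so $\Q=\mathcal E_\eps\P$ is a probability measure. The functional $S_\mu(u)$ is a smooth function of $\J u|_{\M_T}$, and $\J X_\mu|_{\M_T}$ is a continuous martingale in every Sobolev space. It\^o's formula and \eqref{polch} thus give
\begin{equation}\label{ito}
e^{S_\mu(X_\mu)}=\mathcal E_\mu\,e^{I_\mu}\quad\text{on }\cG_\mu,\qquad I_\mu:=S_1(X_1)+\int_\mu^1R_r(X_r)\,\frac{dr}r .
\end{equation}
By Girsanov's theorem, the process
$$
X'_\mu=X_\mu-\int_\mu^1\one_{\cG_r}U_r(X_r)\,\frac{dr}r
$$
has under $\Q$ the law that $(X_\mu)$ has under $\P$. Put $\vartheta_0=\min(h/2,\delta/8)$. On $\cG_r$, Proposition~\ref{P:action}(i) yields
\begin{equation}\label{good}
\begin{gathered}
|S_1(X_1)|\ls\Theta^qT^{\vartheta_0},\qquad |R_r(X_r)|\ls\Theta^qT^{\vartheta_0}r^{1/2},\\
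\|U_r(X_r)\|_{E_T}+|U_r(X_r)|_r\ls\Theta^qT^{\vartheta_0}r^{\delta/2}.
\end{gathered}
\end{equation}
Since $|\cdot|_\mu\le|\cdot|_r$ for $\mu\le r$, we obtain for all $\mu\in[\eps,1]$
\begin{equation}\label{shift}
\|X_\mu-X'_\mu\|_{E_T}+|X_\mu-X_\mu'|_\mu\ls\Theta^qT^{\vartheta_0}.
\end{equation}

\textit{Step 3.} Put
$$
a(\mu)=\E\bigl[\Psi(X_\mu)e^{S_\mu(X_\mu)}\one_{\cG_\mu}\bigr]=\E_\Q\bigl[\Psi(X_\mu)e^{I_\mu}\one_{\cG_\mu}\bigr],
$$
so that $a(\eps)=\E[\Psi(X)Z(X)\one_{\cG_\eps}]$. We claim that, for fixed $\Theta$, $a(\mu)-a(\eps)\to0$ as $\mu\to0$, uniformly in $\eps\le\mu$ and in $\Psi$. By \eqref{good}, $|I_\mu|\ls\Theta^q$ on $\cG_\mu$, and $|I_\eps-I_\mu|\ls\Theta^q\mu^{1/2}$ on $\cG_\eps$. Next,
$$
\|X_\eps-X_\mu\|_{E_T}\le\|X'_\eps-X'_\mu\|_{E_T}+C\Theta^q\mu^{\delta/2},
$$
which tends to zero in $\Q$-probability by Lemma~\ref{L:gauss}(i). Finally, by \eqref{shift},
$$
\Q(\cG_\mu\setminus\cG_\eps)\le\P\Bigl(\mu^{\kappa/2}\sup_rr^{\kappa/2}\br{X_r}_r+C\Theta^q\mu^\kappa\ge\Theta\Bigr),
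$$
which tends to zero by Lemma~\ref{L:gauss}(ii). This proves the claim.

\textit{Step 4.} Fix $\mu\in2^{-\mathbb N}$ and let $\eps\to0$. By Lemma~\ref{L:gauss}(iv) and Proposition~\ref{P:action}(ii), the random elements $X_\mu$, $S_\mu(X_\mu)$ and $\sup_{r\in[\mu,1]}r^\kappa\br{X_r}_r$ converge in probability. Choose $\Theta$ outside the countable set of atoms of the limits of these suprema. Then $\one_{\cG_\mu}$ converges too. Since $S_\mu(X_\mu)$ is bounded on $\cG_\mu$, the number $a(\mu)$ converges, uniformly in $\Psi$. Its limit depends neither on $\rho$ nor on the approximating data. Letting first $\eps\to0$, then $\mu\to0$, and then $\Theta\to\infty$, we obtain the required convergence from Steps 3 and 1. The continuity of $\cP^T_f$ follows by a diagonal argument.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(ii)]
Take $\Theta=T^{-\vartheta_0/(2q)}$. For small $T$ the left-hand side of \eqref{shift} is at most $1$. By Lemma~\ref{L:gauss} applied to $X'$, the event $\cG_\eps\cap\{\|X\|_{E_T}\le\Theta\}$ then has $\Q$-probability at least $1-C/\Theta$. By \eqref{ito} and \eqref{good},
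$$
\P(\|u^\eps\|_{E_T}\le\Theta)\ge e^{-CT^{\vartheta_0/2}}(1-C/\Theta).
$$
Closed balls are closed in $\widehat E_T$, so this bound passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(iii)]
Replacing $f$ by $\lambda f$ multiplies $S^k$ and $U^k$ by $\lambda^k$. Below, $S^1$ and $U^1$ refer to $f$, and all other objects to $\lambda f$. Let $\Theta=|\lambda|^{-\eta}$ with $\eta>0$ small. All error terms will be uniform in $\eps$. The bounds \eqref{good} and \eqref{shift} gain a factor $|\lambda|$. Hence, by Lemma~\ref{L:gauss}, the event $\cG_\eps\cap\{\|X\|_{E_T}\le\Theta\}$ has probability $1-O(\lambda^2)$ under both $\P$ and $\Q$. On it, $e^{I_\eps}=1+\lambda S^1_1(X_1)+O(\lambda^2\Theta^{2q})$. With $\Psi=e^{i\br{X,\phi}}$ we obtain, using \eqref{shift} in the term of first order,
$$
\E[\Psi Z\one_{\cG_\eps}]=\E[\mathcal E_\eps\Psi]+\lambda\E[\Psi S^1_1(X_1)]+o(\lambda).
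$$
Let $\Psi_r=\E[\Psi\,|\,X_r]$. The covariation of the martingales $\mathcal E_r$ and $\Psi_r$ gives
$$
\E[\mathcal E_\eps\Psi]=\E\Psi+i\int_\eps^1\E\bigl[\mathcal E_r\Psi_r\one_{\cG_r}\br{U_r(X_r),\phi}\bigr]\frac{dr}r .
$$
The bound on $R^{k,k'}$ controls the quadratic variation of $\log\mathcal E$, and shows that $\E|\mathcal E_r-1|\ls1\wedge(|\lambda|\Theta^qr^{-(d+2)/2})$. Also $\one_{\cG_r}|\br{U_r,\phi}|\ls|\lambda|\Theta^qr^{\delta/2}$. For small $\eta$ we may therefore replace $\mathcal E_r$ by $1$, and then $\one_{\cG_r}U_r$ by $\lambda U^1_r$, at a cost $o(\lambda)$. The same covariation formula, applied to the martingale $S^1_r(X_r)$, now yields
$$
\E[\Psi Z\one_{\cG_\eps}]=\E\Psi+\lambda\E[\Psi S^1_\eps(X)]+o(\lambda).
$$
Since $S^1_\eps(X)$ is an It\^o integral, it has mean zero. Taking $\phi=0$ gives $\E[Z\one_{\cG_\eps^c}]=o(\lambda)$. Hence the indicator can be dropped, and $\P(\|u^\eps\|_{E_T}>\Theta)=o(\lambda)$. The latter fact allows us to apply part (i) to the function $e^{i\br{u,\phi}}$ with an error $o(\lambda)$. Finally, Gaussian integration by parts gives
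$$
\E[\Psi S^1_\eps(X)]=i\int_{\M_T}\rho^*G^*\phi\cdot\E\bigl[\Psi\,(\W_\eps f)(\rho X,\nabla\rho X)\bigr]dz .
$$
The factor $\Psi/\E\Psi$ shifts $X$ by $i\psi$, so this converges to the right-hand side of \eqref{response}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:drift}]
Choose an admissible $\delta\in(h/2,h\alpha+\theta_0]$, with $\delta>\theta_0/2$ if $\alpha>\frac12-\frac1h$. Then $\cC^\alpha\subset\sF_\delta$. If $\delta>\theta_0/2$, there are no counterterms. In any case $c^k_2=0$, since $2\delta>\theta_2$, and $c^k_1=0$ by Proposition~\ref{P:counter}(i).

By induction and Proposition~\ref{P:counter}(ii) with $\ell=1$, the homogeneous polynomials $b\mapsto c^k_\eps(b)$ are bounded for the supremum norm, uniformly in $\eps$, and $c^k_\eps(b)$ converges pointwise. Put $c(b)=\lim_{\eps\to0}c_\eps(b)$. A bounded polynomial is Lipschitz on bounded sets, and $c_\eps$ commutes with translations. Hence, for a bounded Lipschitz $b$, the drifts $\W_\eps(b+c_\eps(b))$ are uniformly bounded, uniformly Lipschitz, and converge locally uniformly to $b+c(b)$. Gronwall's lemma and the Schauder estimate give $u^{\eps,b}\to u[b+c(b)]$ in $E_T$. So $\cP^T_b$ is the law of $u[b+c(b)]$, and the result follows from the continuity in Theorem~\ref{T:main}(i).
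\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:examples}]
Here $(\theta_0,\theta_1,\theta_2)=(\frac32,1,\frac12)$. Take $\delta$ slightly below $3/4$ in case (i), and slightly below $1/4$ in case (ii). Put $\ell=\omega^{-2}$. Then $\|b_\omega\|_\infty\le\ell^{\delta-\theta_0}$ and $b_\omega\to0$ in $\sF_\delta$. Define graded data recursively by $f^1=b_\omega$ and $f^k=m^k-c^k$ for $k\ge2$. Here $m^k=0$ in case (i), and $m^k$ is the mean of $c^k_0$ in case (ii). The nonlinearity in \eqref{approx} is then $\W_\eps b_\omega+\sum_km^k$.

We check by induction that the data are bounded when $\eps$ is small enough depending on $\omega$. By translation invariance, $c^k_j$ is independent of $a_2$ and $2\pi/\omega$-periodic in $a_1$. By Proposition~\ref{P:counter}(ii), it is $O(\omega^{-2(k\delta-\theta_j)})$. Its mean-zero part is therefore bounded in $\cC^{2(k\delta-\theta_j)}$, and tends to zero as a distribution when $\omega\to\infty$. Since $c^k_1=0$, the only nonzero means in the data are that of $f^2_0$ in case (i) and that of $f^2_2$ in case (ii). They are given by Proposition~\ref{P:counter}(iii). This completes the induction.

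For fixed $\omega$ the constants $m^k$ are bounded in $\eps$. As in the previous proof, we can choose $\eps=\eps(\omega)\to0$ so small that, with $m_\omega=\sum_km^k$, the difference $u^\eps-u[b_\omega+m_\omega]$ tends to zero in probability. Along this sequence the data converge to $(0,f^2,0,\dots)$, where $f^2=4e_2$ in case (i) and $f^2=-16p_1^2e_2$ in case (ii). By Theorem~\ref{T:main}(i) for graded data, the limit in law is the same as for these fixed data. For them all counterterms vanish, by Proposition~\ref{P:counter}(i), and the solution of \eqref{approx} is
$$
X+G\rho\bigl[\one_{t\ge0}(\W_\eps f^2)(\partial_x\rho X^1)\bigr].
$$
It converges in $E_T$ to the stated limit. In case (ii) this is the standard convergence of the Wick square of $\partial_x\rho X^1$ in the parabolic H\"older spaces of order below $-1$.
\end{proof}

\section{Functionals at a given scale}\label{S:tools}

\subsection{Statements of the lemmas}

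A \emph{field} is a pair $\Phi=(\ph,\tp)$ of smooth functions $\M\to\R^n$ whose derivatives grow at most polynomially. Put $\br y_\mu=1+|y|/\mu$ for $y\in\M$, and
\begin{align*}
|\Phi|_{z,\mu,N}&=\sup_{y\in\M}\br{y-z}_\mu^{-N}\Bigl(\sum_{|\bj|\le2}\mu^{|\bj|-h}|\partial^{\bj}\ph(y)|+\mu^{d+h}|\tp(y)|\Bigr),\\
[\Phi]_{z,\mu,N}&=1+|(\ph-\ph(z),\tp)|_{z,\mu,N}.
\end{align*}
A single function $\ph$ stands for $(\ph,0)$. We omit the base point $z$ when it is $0$.

\begin{definition}
Let $H$ be a functional that is smooth along finite-dimensional affine spaces of fields. We write $H=O_{z,\mu}(A)$ if there is $q$ such that for all $i\ge0$ and $N\ge4$
$$
|D^iH(\Phi)[\Psi_1,\dots,\Psi_i]|\le C_{i,N}\,A\,[\Phi]_{z,\mu,N}^q\prod_{l=1}^i|\Psi_l|_{z,\mu,N}.
$$
For a family of functionals, $q$ and $C_{i,N}$ are required to be uniform.
\end{definition}

Such a functional is concentrated near $z$ and bounded with respect to the value $\ph(z)$. It is important that $q$ does not depend on $N$. Each operation below increases $q$ by a controlled amount, and we shall perform finitely many of them.

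A \emph{block kernel} $\K=(K_{11},K_{12},K_{22})$ is a triple of smooth scalar kernels, with $K_{11}$ and $K_{22}$ even. It pairs $\ph^i(y)$ with $\ph^i(y')$, $\ph^i(y)$ with $\tp^i(y')$, and $\tp^i(y)$ with $\tp^i(y')$, through the respective kernel at $y-y'$. We regard it as a symmetric tensor. Its contractions with $D^2H$ and with $DH\otimes DH'$ are denoted by $\Delta_\K H$ and $\br{DH,\K DH'}$. We say that $\K$ has \emph{scale $\mu$ and decay $M$} if for all $\bj$
$$
\mu^{-2h}|\partial^{\bj}K_{11}(y)|+\mu^{d}|\partial^{\bj}K_{12}(y)|+\mu^{2d+2h}|\partial^{\bj}K_{22}(y)|\le C_{\bj}\,\mu^{-|\bj|}\br y_\mu^{-M}.
$$

\begin{lemma}[Contraction]\label{L:contr}
Let $\mu\le1$.
\begin{enumerate}
\item[\rm(i)] If $\K$ has scale $\mu$ and decay $M$, then $\K=\sum_l\Psi_l\otimes\Psi_l'$, where for $N\ge M+d+3$ and all $z,z'$
$$
\sum_l|\Psi_l|_{z,\mu,N}|\Psi'_l|_{z',\mu,N}\ls\br{z-z'}_\mu^{-M}.
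$$
\item[\rm(ii)] Let $\K$ have scale $\mu$ and every decay. If $H=O_{z,\mu}(1)$ and $H'=O_{z',\mu}(1)$, then $\Delta_\K H=O_{z,\mu}(1)$ and $\br{DH,\K DH'}=O_{z,\mu}(\br{z-z'}_\mu^{-M})$ for every $M$.
\end{enumerate}
\end{lemma}

We turn to the passage between scales. Put $\dot C_\mu=\rho\rho^*\dot{\mathsf C}_\mu$. For $\eps\le r\le\mu\le\infty$, the field $\mathsf X^{r,\mu}=\rho(X_r-X_\mu)$ has covariance $\int_r^\mu\dot C_s\,ds/s$. Let
$$
Y^{r,\mu}=\mathsf X^{r,\mu}-\mathsf X^{r,\mu}(0),\qquad \Pi_{r,\mu}H(\ph,\tp)=\E H(\ph+\mathsf X^{r,\mu},\tp).
$$
Taking variances of one component, put
$$
v_\mu=\eps^{2h}+\Var\mathsf X^{\eps,\mu}(0),\quad\sigma_\mu=\Var\partial_{x_1}\mathsf X^{\mu,\infty}(0),\quad
\W_\mu=\exp\bigl(\tfrac12v_\mu\Delta_a-\tfrac12\sigma_\mu\Delta_p\bigr).
$$
For $\mu=\eps$ this agrees with the earlier definition. We identify a function $g(a,p)$ with the functional $g(\ph(z),\nabla\ph(z))$. Covariances are even, so $\mathsf X^{r,\mu}(z)$ and $\nabla\mathsf X^{r,\mu}(z)$ are independent. Hence $\Pi_{r,\mu}\W_rg=\W_\mu g$. By Lemma~\ref{L:kernels}(i), $v_\mu\asymp\mu^{2h}$ and $\sigma_\mu\ls\mu^{2h-2}$ for $\mu\le1$. The usual heat semigroup bounds on $\R^n$ therefore give
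\begin{equation}\label{Wbounds}
\W_\mu(g_jp^{\otimes j})=O_\mu\bigl(\mu^{\theta_j-\theta_0}\|g_j\|_\infty\bigr),\qquad\W_\mu g=O_\mu\bigl(\mu^{\beta-\theta_0}\|g\|_{\sF_\beta}\bigr).
\end{equation}

For a general functional, $\partial_a$ and $\Delta_a$ denote derivatives along constant fields $\ph$. Let $\mathsf x=(\sin(2\pi x_i)/2\pi)_{i\le d}$, a periodic substitute for $x$. Let $\mathsf TH(a,p)$ be the Taylor polynomial of degree two of $p\mapsto H(a+p\,\mathsf x)$ at $p=0$. Put
$$
\mathsf d_{r,\mu}=\int_r^\mu\bigl(\dot C_s-\dot C_s(0)\bigr)\frac{ds}s,\qquad\mathsf M_{r,\mu}H=\sum_{i=1}^nD^2H[e_i,\mathsf d_{r,\mu}e_i].
$$
With $i_*=\lceil2/h\rceil$, we define the \emph{local part} of a functional $H(\ph)$ at scale $r$ by
\begin{equation}\label{defloc}
\Loc_rH=\mathsf T\,\E H_1(\cdot+Y^{r,\infty}),\qquad H_1=\sum_{0\le i,i'<i_*}\frac{(-v_r\Delta_a/2)^{i'}\,\mathsf M_{r,\infty}^i}{i'!\,i!}\,H .
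\end{equation}
It is a nonlinearity of the same form as $f$.

\begin{lemma}[Averaging and localization]\label{L:loc}
Let $\eps\le r\le\mu\le1$ and $H=O_r(A)$.
\begin{enumerate}
\item[\rm(i)] If $H$ is homogeneous of degree $m\ge0$ in $\tp$, then $\Pi_{r,\mu}H=O_\mu\bigl(A(r/\mu)^{m(d+h)}\bigr)$.
\item[\rm(ii)] If $H$ does not depend on $\tp$, then $\|\partial_a^{\bi}(\Loc_rH)_j\|_\infty\le C_{\bi}Ar^{\theta_0-\theta_j-|\bi|h}$ and
$$
\Pi_{r,\mu}H-\W_\mu\Loc_rH=O_\mu\bigl(A(r/\mu)^{\theta_0}\bigr).
$$
\end{enumerate}
\end{lemma}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma~\ref{L:contr}]
(i) Take a smooth partition of unity $(\chi_b)$ adapted to parabolic boxes of side comparable to $\mu$, with centers $y_b$. Expand $\chi_b(y)\K(y-y')\chi_{b'}(y')$ in a Fourier series on a slightly larger product of boxes, and multiply each term by cutoffs equal to one on the supports of $\chi_b$ and $\chi_{b'}$. The coefficients decay rapidly. Hence the pair $(b,b')$ contributes at most
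$$
C\br{z-y_b}_\mu^{-N}\br{y_b-y_{b'}}_\mu^{-M}\br{y_{b'}-z'}_\mu^{-N}
$$
to the sum. Now use $\br{z-z'}_\mu\le\br{z-y_b}_\mu\br{y_b-y_{b'}}_\mu\br{y_{b'}-z'}_\mu$ and sum over $b,b'$.

(ii) The norms decrease in $N$, so the first claim follows from (i). For the second, fix $i$ and $N$. Moving the base point from $z'$ to $z$ in $|\cdot|_{z',\mu,N}$ or $[\,\cdot\,]_{z',\mu,N}$ costs a factor $C\br{z-z'}_\mu^N$. Apply (i) with decay $M'=M+N(q+i)$, and apply the hypotheses on $H,H'$ with a weight exponent $N'\ge\max(N,M'+d+3)$. Then lower $N'$ to $N$ in the factors that contain $\Phi$ and the $i$ directions, and move their base points to $z$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:loc}]
Put $L=\mu/r$. We start with a deterministic estimate. Write $\ph=a+\psi$ with $a=\ph(0)$, and $\psi=p\,\mathsf x+\psi''$ with $p=\nabla\ph(0)$. Then
\begin{equation}\label{scaling}
|p\,\mathsf x|_{r,N+2}+|\psi|_{r,N+2}\ls L^{h-1}|\psi|_{\mu,N},\qquad|\psi''|_{r,N+2}\ls L^{h-2}|\psi|_{\mu,N}.
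\end{equation}
Indeed, $|p|\ls\mu^{h-1}|\psi|_{\mu,N}$, and both $\partial_t\psi''$ and $\nabla^2\psi''$ are $\ls\mu^{h-2}\br y_\mu^N|\psi|_{\mu,N}$. As $\psi''$ and $\nabla\psi''$ vanish at the origin, $\psi''(y)$ obeys the same bound with an extra factor $|y|^2$. The gradient of $\psi''$ is bounded by interpolation on boxes of side $r$.

Changing the units of length and of the field, we may assume that $r=1$, $\mu=L$ and $A=1$. Since $\nabla\dot C_s(0)=0$, the same argument and Lemma~\ref{L:kernels}(i) give $|\dot C_s-\dot C_s(0)|_{1,2}\ls s^{2h-2}$. Hence
\begin{equation}\label{dbound}
|\mathsf d_{1,L}|_{1,2}+|\mathsf d_{1,\infty}|_{1,2}\ls1,\qquad|\mathsf d_{L,\infty}|_{1,2}\ls L^{2h-2}.
\end{equation}
In particular $H_1=O_1(1)$. By Lemma~\ref{L:gauss}(iii), averaging over $Y^{1,L}$ or $Y^{1,\infty}$ preserves the class $O_1(1)$. So does averaging over any random constant field. This proves the bound on the coefficients of $\Loc_1H$. Together with \eqref{Wbounds}, it also proves the lemma for $L\le4$. From now on $L>4$.

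\textit{Step 1.} Write $H'=O^*(A)$ if $\partial_a^{\bi}H'=O_1(AL^{-|\bi|h})$ for all $\bi$, with a common exponent $q$. We claim that $O^*(A)$ implies $O_L(A)$. Split each direction of differentiation into its value at the origin and the rest. The value is at most $L^h$ times the norm of the direction at scale $L$, and this is compensated by the factor $L^{-h}$. The rest is controlled by \eqref{scaling} and by $|(0,L^{d+h}\tp)|_{1,N}\le|(0,\tp)|_{L,N}$. If $H'$ is homogeneous of degree $m$ in $\tp$, then $H'(\ph,\tp)=L^{-m(d+h)}H'(\ph,L^{d+h}\tp)$, and the same argument gives $H'=O_L(AL^{-m(d+h)})$.

\textit{Step 2.} Let $\eta=\mathsf X^{1,L}(0)$, and let $\eta'$ be a copy of $\eta$ that is independent of $\mathsf X^{1,L}$. For $s\in[0,1]$ put
$$
\Pi^sH(\ph,\tp)=\E H\bigl(\ph+s\eta+\sqrt{1-s^2}\,\eta'+Y^{1,L},\tp\bigr),
$$
so that $\Pi^1=\Pi_{1,L}$. We claim that, uniformly in $s$,
\begin{equation}\label{smoothing}
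H'=O_1(1)\quad\Longrightarrow\quad\Pi^sH'=O^*(1).
\end{equation}
If $s\le1/2$, integrate by parts in $\eta'$, whose variance is comparable to $L^{2h}$. If $s\ge1/2$, let $\Sigma$ be the covariance of $\mathsf X^{L/2,L}$ and let $\zeta=\mathsf X^{L/2,L}(0)$. Then $\Sigma(0)\asymp L^{2h}$, and $\mathsf X^{1,L}-\zeta\,\Sigma/\Sigma(0)$ is independent of $\zeta$. The function $g=\Sigma/\Sigma(0)-1$ satisfies $|g|_{1,2}\ls L^{-2}$. Inside the expectation, $\partial_{\zeta_i}$ acts as $s\partial_{a_i}+D_{ge_i}$, where $D_{ge_i}$ is the derivative in the direction $ge_i$. We therefore write
$$
\partial_{a_i}=s^{-1}\bigl((s\partial_{a_i}+D_{ge_i})-D_{ge_i}\bigr)
$$
and expand $\partial_a^{\bi}$. Each factor $s\partial_{a_i}+D_{ge_i}$ yields $L^{-h}$ by integration by parts in $\zeta$. Each factor $D_{ge_i}$ yields $L^{-2}\le L^{-h}$. This proves \eqref{smoothing}. With Step 1, it proves part (i).

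\textit{Step 3.} Let $H$ be independent of $\tp$. The covariance of the field that defines $\Pi^s$ is affine in $s$, with slope $\mathsf d_{1,L}(y)+\mathsf d_{1,L}(y')$. Gaussian interpolation gives $\partial_s\Pi^sH=\Pi^s\mathsf M_{1,L}H$. Every factor $\mathsf M$ contains a derivative $\partial_a$. Taylor's formula in $s$, \eqref{dbound} and \eqref{smoothing} thus yield
$$
\Pi_{1,L}H=\Pi^0\sum_{i<i_*}\frac{\mathsf M_{1,L}^i}{i!}H+O^*(L^{-i_*h})
=\Pi^0\sum_{i<i_*}\frac{\mathsf M_{1,\infty}^i}{i!}H+O^*(L^{h-2}).
$$
In the second equality we used that each term of the difference contains a factor $\mathsf M_{L,\infty}$, which yields $L^{2h-2}L^{-h}$.

Under $\Pi^0$ the constant part of the field is independent of $Y^{1,L}$, and averaging over it is the operator $e^{(v_L-v_1)\Delta_a/2}$. For $v\in[v_L-v_1,v_L]$ we have $v\asymp L^{2h}$, so $e^{v\Delta_a/2}$ maps $O_1(1)$ to $O^*(1)$. Taylor's formula in $v$ around $v_L$ gives
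\begin{equation}\label{decoupled}
\Pi_{1,L}H=e^{v_L\Delta_a/2}H_2+O^*(L^{h-2}),\qquad H_2:=\E H_1(\cdot+Y^{1,L})=O_1(1).
\end{equation}

\textit{Step 4.} Put $H_3=e^{v_L\Delta_a/2}H_2=O^*(1)$. In the notation of \eqref{scaling},
\begin{align*}
H_3(\ph)-\mathsf TH_3(a,p)={}&\int_0^1DH_3(a+p\,\mathsf x+s\psi'')[\psi'']\,ds\\
&+\frac12\int_0^1(1-s)^2D^3H_3(a+sp\,\mathsf x)[p\,\mathsf x,p\,\mathsf x,p\,\mathsf x]\,ds .
\end{align*}
Here $a$, $p\,\mathsf x$ and $\psi''$ are linear in $\ph$. Any derivative of the right-hand side retains one factor of the type $\psi''$, or three of the type $p\,\mathsf x$. By \eqref{scaling} and the argument of Step 1, the right-hand side is $O_L(L^{h-2}+L^{3h-3})$. This is $O_L(L^{h-2})$, because $h\le1/2$. By \eqref{decoupled},
\begin{equation}\label{taylored}
\Pi_{1,L}H=e^{v_L\Delta_a/2}\,\mathsf TH_2+O_L(L^{-\theta_0}).
\end{equation}

\textit{Step 5.} It remains to compare $\mathsf TH_2$ with $\Loc_1H=\mathsf T\,\E H_2(\cdot+Y^{L,\infty})$. Write $Y^{L,\infty}=P\,\mathsf x+Y''$, where $P=\nabla Y^{L,\infty}(0)$ has independent Gaussian entries of variance $\sigma_L$. By Lemma~\ref{L:gauss}(iii) and \eqref{scaling}, the $L_m(\Omega)$ norms of $|P|$ are $O(L^{h-1})$ and those of $|Y''|_{1,6}$ are $O(L^{h-2})$, for every finite $m$. Hence, for $j\le2$ and uniformly in $a$,
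$$
\partial_p^j\,\E H_2\bigl(a+(p+P)\mathsf x+Y''\bigr)\big|_{p=0}=\E\,\partial_p^j\mathsf TH_2(a,P)+O\bigl(L^{h-2}+L^{(3-j)(h-1)}\bigr).
$$
Both errors are at most $L^{-\theta_j}$. In other words, $\Loc_1H=e^{\sigma_L\Delta_p/2}\,\mathsf TH_2+g'$ with $\|g'_j\|_\infty\ls L^{-\theta_j}$. By \eqref{Wbounds},
$$
\W_L\Loc_1H=e^{v_L\Delta_a/2}\,\mathsf TH_2+O_L(L^{-\theta_0}).
$$
Together with \eqref{taylored}, this proves part (ii).
\end{proof}

\section{Proofs of key propositions}\label{S:key}

\subsection{Proof of Proposition \ref{P:action}}

\textit{Step 1: reduction to a causal flow.}
Let $\K$ be a block kernel with $K_{11}$ positive semidefinite. On functionals that are polynomial in $\tp$, define $\Pi_\K$ as the Gaussian average in $\ph$ with covariance $K_{11}$, composed with $\exp(\frac12\Delta_{(0,K_{12},K_{22})})$. The exponential series terminates. We have $\Pi_\K\Pi_{\K'}=\Pi_{\K+\K'}$. If $\K$ is the covariance of a Gaussian field, then $\Pi_\K$ is the average over this field, by Gaussian integration by parts. All identities in this step are between formal power series in $\lambda$.

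Treat $\ph$ and $\tp$ as independent variables, and put
$$
\cV_\eps(\Phi)=\sum_k\lambda^k\int_{\M_T}\tp\cdot\W_\eps(f^k+c^k)(\ph,\nabla\ph)\,dz .
$$
By \eqref{density}, $Z_\lambda(u)$ equals $\Pi_{(0,0,-\rho\rho^*\cA^{\nu-1})}e^{\cV_\eps}$ evaluated at $\J u$. Since $\cA^{-1}\cL^*=G$, the field $\J(X-X_\mu)$ has covariance
$$
\bigl(\rho\rho^*\mathsf C^{<\bar\mu},\ \rho^2G(1-\Lambda_{\bar\mu}),\ \rho\rho^*\cA^{\nu-1}(1-\Lambda_{\bar\mu})\bigr).
$$
Fix a smooth function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and let $G^{<s}(t,x)=\chi(t/s^2)G(t,x)$. The sum of the two block kernels above is $\K_\mu+\K'_\mu$, where
\begin{align*}
\K_\mu&=\bigl(\rho\rho^*\mathsf C^{<\bar\mu},\ \rho^2G^{<\bar\mu},\ 0\bigr),\\
\K'_\mu&=\bigl(0,\ \rho^2(G(1-\Lambda_{\bar\mu})-G^{<\bar\mu}),\ -\rho\rho^*\cA^{\nu-1}\Lambda_{\bar\mu}\bigr).
\end{align*}
Consequently,
\begin{equation}\label{twostep}
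\sum_k\lambda^kS^k_\mu(u)=\bigl(\log\Pi_{\K'_\mu}e^{\cV_\mu}\bigr)(\J u),\qquad\text{where}\quad\cV_\mu:=\log\Pi_{\K_\mu}e^{\cV_\eps}.
\end{equation}

We have $\cV_\mu(\ph,0)=0$. Indeed, expand $e^{\cV_\eps}$ into multiple integrals. At $\tp=0$ every factor $\tp(z_i)$ must be paired through $\rho^2G^{<\bar\mu}$ with a field $\ph$ at a strictly later point $z_{i'}$. This is impossible for the latest point.

For $z\in\M_T$ let $F^k_\mu(z)$ be the coefficient of $\lambda^k$ in $\delta\cV_\mu/\delta\tp(z)$. Let $F^{k,m}_\mu(z)$, $0\le m<k$, be its part of degree $m$ in $\tp$. Since $\cV_\mu(\ph,0)=0$,
$$
\cV_\mu=\sum_k\lambda^k\int_{\M_T}V^k_\mu(z)\,dz,\qquad V^k_\mu(z):=\sum_m\frac1{m+1}\,\tp(z)\cdot F^{k,m}_\mu(z).
$$
Write $\dot\K_\mu=\mu\partial_\mu\K_\mu=(\dot C_\mu,\dot G_\mu,0)$. Then $\mu\partial_\mu\cV_\mu=\frac12\Delta_{\dot\K_\mu}\cV_\mu+\frac12\br{D\cV_\mu,\dot\K_\mu D\cV_\mu}$. We differentiate this equation in $\tp(z)$ and apply Duhamel's formula. Let $B^{k,m}_r(z)$ be the part of degree $m$ in $\tp$ of
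\begin{equation}\label{source}
B^k_r(z)=\tfrac12\Delta_{(0,\dot G_r,0)}F^k_r(z)+\sum_{k'+k''=k}\int_{\M_T}\br{DF^{k'}_r(z),\dot\K_rDV^{k''}_r(z')}\,dz' .
\end{equation}
We obtain
\begin{equation}\label{duhamel}
F^{k,m}_\mu(z)=\one_{m=0}\,\W_\mu(f^k+c^k)+\int_\eps^\mu\Pi_{r,\mu}B^{k,m}_r(z)\,\frac{dr}r .
\end{equation}
Note that $B^{k,m}$ involves only $F^{k,m+1}$ and terms of order less than $k$. Thus \eqref{source}--\eqref{duhamel} is a recursion, upwards in $k$ and, for fixed $k$, downwards in $m$.

\textit{Step 2: the counterterms.}
Define $\bar F$, $\bar V$ and $\bar B$ by the same recursion with $\M$ in place of $\M_T$. They are translation covariant and independent of $T$. In the course of the recursion we choose
\begin{equation}\label{counter}
c^k_j=-\one_{k\delta<\theta_j}\int_\eps^1(g^k_r)_j\,\frac{dr}r,\qquad g_r^k:=\Loc_r\bar B^{k,0}_r(0).
\end{equation}
The algebraic properties stated in the proposition are immediate from this definition. We prove by induction that for $k\le k_*$ and $\eps\le\mu\le1$
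\begin{equation}\label{bulk}
\bar B^{k,m}_\mu(z),\ \bar F^{k,m}_\mu(z)=O_{z,\mu}(\mu^{k\delta-\theta_0}).
\end{equation}
Assume this at all earlier stages of the recursion. Since $\tp(z)=O_{z,\mu}(\mu^{-d-h})$, we have $\bar V^{k''}_\mu(z)=O_{z,\mu}(\mu^{k''\delta-d-2})$ for $k''<k$. By Lemma~\ref{L:kernels}(i), Lemma~\ref{L:contr}(ii) applies to both terms of \eqref{source}. The integral over $z'$ gives a factor $\mu^{d+2}$. This proves \eqref{bulk} for $\bar B^{k,m}$.

If $m\ge1$, then $m(d+h)\ge\theta_0$. By Lemma~\ref{L:loc}(i), $\Pi_{r,\mu}\bar B^{k,m}_r=O_\mu(r^{k\delta}\mu^{-\theta_0})$. Integration over $r$ gives \eqref{bulk} for $\bar F^{k,m}$.

If $m=0$, we insert \eqref{counter} into \eqref{duhamel} and obtain
\begin{equation}\label{renorm}
\begin{aligned}
\bar F^{k,0}_\mu={}&\W_\mu f^k+\int_\eps^\mu\bigl(\Pi_{r,\mu}\bar B^{k,0}_r-\W_\mu g^k_r\bigr)\frac{dr}r\\
&+\sum_{j:\,k\delta>\theta_j}\int_\eps^\mu\W_\mu\bigl((g^k_r)_jp^{\otimes j}\bigr)\frac{dr}r-\sum_{j:\,k\delta<\theta_j}\int_\mu^1\W_\mu\bigl((g^k_r)_jp^{\otimes j}\bigr)\frac{dr}r .
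\end{aligned}
\end{equation}
The first term is $O_\mu(\mu^{k\delta-\theta_0})$ by \eqref{Wbounds}. By Lemma~\ref{L:loc}(ii), the first integrand is $O_\mu(r^{k\delta}\mu^{-\theta_0})$ and
\begin{equation}\label{gbound}
\|(g^k_r)_j\|_\infty\ls r^{k\delta-\theta_j}.
\end{equation}
By \eqref{Wbounds}, the other integrands are $O_\mu(r^{k\delta-\theta_j}\mu^{\theta_j-\theta_0})$. In each integral the main contribution comes from $r\asymp\mu$, which proves \eqref{bulk}. Moreover, \eqref{gbound} gives $\|c^k_j\|_\infty\ls\eps^{k\delta-\theta_j}$. Since $\sigma_\eps\ls\eps^{\theta_2-\theta_0}$, the bound on $\mathfrak f_j$ follows.

\textit{Step 3: the ends of the time interval.}
For $z=(t,x)$ with $0<t<T$ put
$$
w_\mu(z)=\Bigl(\frac{\mu^2}{t\wedge(T-t)}\Bigr)^{\theta_0/2}.
$$
As $\theta_0/2=1-h/2<1$, this weight is integrable. For every $M>d+2$ and $y\in\M$,
\begin{equation}\label{wint}
\int_{\M_T}(1+w_\mu)\,dz\ls T^{h/2},\qquad
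\int_{\M_T}\frac{1+w_\mu(z')}{\br{y-z'}_\mu^{M}}\,\frac{dz'}{\mu^{d+2}}\ls(1\wedge T\mu^{-2})^{h/2}.
\end{equation}
For the second bound, integrate in space and cut $[0,T]$ into intervals of length $\mu^2$. For $M\ge d+5$ we also have
\begin{equation}\label{wint2}
\int_\M\bigl(w_\mu(z')\one_{\M_T}(z')+\one_{\M\setminus\M_T}(z')\bigr)\br{z-z'}_\mu^{-M}\frac{dz'}{\mu^{d+2}}\ls w_\mu(z).
\end{equation}
Indeed, if $|t-t'|\le\frac12(t\wedge(T-t))$, then $z'\in\M_T$ and $w_\mu(z')\ls w_\mu(z)$. Otherwise $\br{z-z'}_\mu^{-\theta_0}\ls w_\mu(z)$, and the remaining decay suffices for \eqref{wint}.

We claim that
\begin{equation}\label{layer}
(B^{k,m}_\mu-\bar B^{k,m}_\mu)(z),\ (F^{k,m}_\mu-\bar F^{k,m}_\mu)(z)=O_{z,\mu}\bigl(\mu^{k\delta-\theta_0}w_\mu(z)\bigr).
\end{equation}
We use the same induction. The first term of \eqref{source} is handled by Lemma~\ref{L:contr}(ii). The difference of the bilinear terms has three parts: $F-\bar F$ paired with $V$ on $\M_T$, then $\bar F$ paired with $V-\bar V$ on $\M_T$, and finally $\bar F$ paired with $\bar V$ outside $\M_T$. We apply Lemma~\ref{L:contr}(ii), followed by \eqref{wint} for the first part and \eqref{wint2} for the other two. This proves \eqref{layer} for $B-\bar B$. Next,
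\begin{equation}\label{difference}
F^{k,m}_\mu-\bar F^{k,m}_\mu=\int_\eps^\mu\Pi_{r,\mu}(B^{k,m}_r-\bar B^{k,m}_r)\,\frac{dr}r .
\end{equation}
Since $r^{-\theta_0}w_r=\mu^{-\theta_0}w_\mu$, Lemma~\ref{L:loc}(i) shows that the integrand is $O_{z,\mu}(r^{k\delta}\mu^{-\theta_0}w_\mu(z))$. This completes the induction. In particular,
\begin{equation}\label{vertex}
V^k_\mu(z)=O_{z,\mu}\bigl(\mu^{k\delta-d-2}(1+w_\mu(z))\bigr).
\end{equation}

\textit{Step 4: proof of (i).}
The first entry of $\K'_\mu$ vanishes, so $\Pi_{\K'_\mu}=\exp(\frac12\Delta_{\K'_\mu})$. By \eqref{twostep}, $S^k_\mu$ is a sum over connected graphs, in which loops and multiple edges are allowed. The vertices are functionals $V^{k_i}_\mu(z_i)$ with $\sum k_i=k$, integrated over $z_i\in\M_T$. The edges are contractions with $\K'_\mu$. Every edge removes a factor $\tp$, so there are finitely many graphs. Likewise, $R^{k,k'}_\mu$ is a finite sum of connected graphs of total order $k+k'$, in which one edge carries $\J\dot{\mathsf C}_\mu\J^*$.

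By Lemma~\ref{L:kernels}(ii), all edges have scale $\mu$ and decay $M_0>d+2$. Fix $N\ge M_0+d+3$, and note that $[\J u]_{z,\mu,N}\ls\br u_\mu$ for $z\in\M_T$. Apply Lemma~\ref{L:contr}(i) to each edge and \eqref{vertex} to each vertex. The integrand of a graph is then at most
$$
C\br u_\mu^q\prod_i\mu^{k_i\delta-d-2}(1+w_\mu(z_i))\prod_{\text{edges }ii'}\br{z_i-z_{i'}}_\mu^{-M_0}
$$
for some $q$. Keep only the edges of a spanning tree, and integrate out its leaves one at a time by the second bound in \eqref{wint}. For the last vertex use the first bound. This gives the estimates for $S^k_\mu$ and $R^{k,k'}_\mu$.

The $i$th component of $\partial^{\bj}U^k_\mu(y)$ is the derivative of the graphs of $S^k_\mu$ in the direction $\partial_y^{\bj}(\J\dot{\mathsf C}_\mu)(\cdot-y)e_i$. This derivative falls on one vertex, say $z_1$. By Lemma~\ref{L:kernels}(ii), the direction has norm $\ls\mu^{h-|\bj|}\br{y-z_1}_\mu^{-M_0}$ at $z_1$. Taking $z_1$ as the last vertex, we can use the second bound in \eqref{wint} for all the integrals. Thus
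$$
|\partial^{\bj}U^k_\mu(y)|\le C_{\bj}\,\mu^{h-|\bj|}(1\wedge T\mu^{-2})^{h/2}\mu^{k\delta}\br u_\mu^q .
$$
The second component of $\J U^k_\mu$ is estimated in the same way, using the second column of $\J\dot{\mathsf C}_\mu\J^*$. It obeys this bound with $\mu^{-d-h}$ in place of $\mu^{h-|\bj|}$. This completes the proof of (i).

\textit{Step 5: proof of (ii).}
Say that a sequence of functionals converges if all the numbers $D^iH(\Phi)[\Psi_1,\dots,\Psi_i]$ do. For fixed positive scales, the kernels, the numbers $v_\mu,\sigma_\mu$ and the fields $\mathsf X^{r,\mu}$ converge as $\eps\to0$, and their limits do not depend on $\rho$ (Lemmas~\ref{L:kernels} and~\ref{L:gauss}). The functional $\W_\mu f^k$ converges, because it tests the coefficients of $f^k$ against Gaussians.

Convergence of functionals with uniform $O_{z,r}$ bounds is preserved by $\Pi_{r,\mu}$ and $\Loc_r$, by dominated convergence and the bounds on one more derivative. It is also preserved by contractions, since in Lemma~\ref{L:contr}(i) only the Fourier coefficients depend on $\eps$. The integrals in \eqref{source}, in \eqref{duhamel} for $m\ge1$, in \eqref{renorm}, in \eqref{difference} and in the graphs are dominated by the bounds proved above. By induction, $\bar B^{k,m}_\mu$, $g^k_\mu$, $\bar F^{k,m}_\mu$, $F^{k,m}_\mu$ and all graphs converge. Their limits are determined by the limiting data. The graphs are locally Lipschitz in $\Phi$, uniformly in $\eps$, and $\J X_\mu$ converges. Hence $S_\mu(X_\mu)$ converges in probability. \qed

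\subsection{Proof of Proposition \ref{P:counter}}

(i) All kernels are even in $x$. If the data have no term linear in $p$, then by induction $\bar B^{k,0}_r(0)$ is invariant under the reflection $x\mapsto-x$ of the field. As $\mathsf x$ is odd, its local part is even in $p$.

In the second situation, all functionals depend only on $\ph^1$ and $\tp^2$, again by induction. Thus every contraction with $\dot G_r$ vanishes. The contractions with $\dot C_r$ in \eqref{source} have degree at least one in $\tp$. Hence $\bar B^{k,0}_r=0$.

(ii) For $\mu\le\ell$ we claim that
$$
\bar F^l_\mu=O_\mu(\ell^{l\delta-\theta_0})\quad(l<k),\qquad
\bar B^l_\mu,\ \bar F^{l,m}_\mu=O_\mu(\ell^{l\delta-2\theta_0}\mu^{\theta_0})\quad(l\le k,\ m\ge1).
$$
This follows by the same induction as before, now without localization. By Lemma~\ref{L:contr}(ii), the bilinear term in \eqref{source} is bounded by $\mu^{\theta_0}$ times the product of the bounds on the two functionals $\bar F$. In \eqref{duhamel} we use the first bound of \eqref{Wbounds} for the first term, and Lemma~\ref{L:loc}(i) for the integral.

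Lemma~\ref{L:loc}(ii) now gives
$$
\|(g^k_r)_j\|_\infty\ls\ell^{k\delta-2\theta_0}r^{2\theta_0-\theta_j},\qquad r\le\ell .
$$
For $r\ge\ell$ we use \eqref{gbound}, which involves only the data of order less than $k$. Integration over $r$ in \eqref{counter} yields the bound on $c^k_j$. If $\ell=1$ and the data are fixed, then $g^k_r$ converges pointwise by Step 5 above, and the last display allows dominated convergence.

(iii) Let $\mathfrak b=\W_\eps b_\omega=e^{-\eps\omega^2/2}b_\omega$. The functional $\bar F^{2,1}_r(0)$ is the integral over $z'$ of the covariance, under $\Pi_{\eps,r}$, of $\mathfrak b(\ph(0))$ and $\tp(z')\cdot\mathfrak b(\ph(z'))$. In \eqref{source}, the first term therefore gives a covariance, and the second gives the corresponding product of expectations. Their sum is
$$
\bar B^{2,0}_r(0)=\int_\M\dot G_r(y)\,\Pi_{\eps,r}\bigl[\bigl(\mathfrak b(\ph(-y))\cdot\nabla_a\bigr)\mathfrak b(\ph(0))\bigr]\,dy .
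$$
The mean of the square bracket over constant shifts of $\ph$ is
$$
\tfrac12\omega^{2\beta+1}e^{-\eps\omega^2}\,(-\sin,\cos)\bigl(\omega(\ph^1(0)-\ph^1(-y))\bigr).
$$
Taking this mean commutes with $\Loc_r$. On functionals that are invariant under constant shifts, \eqref{defloc} reduces to $\Loc_r=\mathsf T\,\Pi_{r,\infty}$. The sine drops out by parity in $x$. Integrating over $r$ and letting $\eps\to0$, we find that the required limit is the term of degree $j$ in $p$ of
$$
\tfrac12\omega^{2\beta+1}e_2\int_\M G^{<1}(y)\,e^{-\omega^2\mathsf D(y)}\bigl(1-\tfrac12\omega^2p_1^2\,\mathsf x(y)^2\bigr)\,dy,\qquad\mathsf D(y)=\tfrac12\E|X^1(y)-X^1(0)|^2 .
$$
Let $\mathsf g_t$ be the heat kernel on $\R$. The Fourier series of the covariance of $X$ shows that $\mathsf D(y)\gtrsim|y|\wedge1$ and that, for $t>0$ and $\omega\to\infty$,
$$
\omega^2\mathsf D(\omega^{-4}t,\omega^{-2}x)\to\mathsf D_\infty(t,x):=\tfrac12\int_\R|x-x'|\,\mathsf g_t(x')\,dx' .
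$$
Since $\partial_t\mathsf D_\infty=\frac12\mathsf g_t$, we have $\int_0^\infty\mathsf g_t(x)e^{-\mathsf D_\infty(t,x)}dt=2e^{-|x|/2}$. The integrals of this function against $1$ and $x^2$ are $8$ and $64$. Substituting $y=(\omega^{-4}t,\omega^{-2}x)$ and using dominated convergence, we obtain the coefficients $\frac12\cdot8=4$ and $-\frac14\cdot64=-16$. \qed

\appendix
\section{Estimates on kernels and Gaussian fields}\label{S:app}

\begin{lemma}\label{L:kernels}
Let $\eps\le\mu\le1$.
\begin{enumerate}
\item[\rm(i)] The kernel $\dot\K_\mu$ has scale $\mu$ and every decay. If $\mu\ge2\eps$, then $\dot C_\mu(0)\gtrsim\mu^{2h}$. The bound $|\partial^{\bj}\dot C_s|\le C_{\bj}s^{2h-|\bj|}$ holds for $s\ge1$ as well.
\item[\rm(ii)] There is $M_0>d+2$ such that $\K'_\mu$ and $\J\dot{\mathsf C}_\mu\J^*$ have scale $\mu$ and decay $M_0$. The two components of $\J\dot{\mathsf C}_\mu$ satisfy the corresponding bounds for $K_{11}$ and $K_{12}$.
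\item[\rm(iii)] We have $|\Lambda_{\bar\mu}u|_\mu\ls\mu^{\gamma-h}\|u\|_*$.
\end{enumerate}
For fixed $\mu$, all these kernels converge with their derivatives as $\eps\to0$. The limits are obtained by replacing $\rho$ by the identity and $\bar\mu$ by $\mu$.
\end{lemma}

\begin{proof}
The kernels are periodizations of kernels on $\R^{1+d}$. We denote the Fourier variable by $\zeta=(\zeta_0,\zeta')$ and put $[\zeta]=1+|\zeta_0|^{1/2}+|\zeta'|$. Call a symbol \emph{regular} if it is a Schwartz function of $(\mu^2\zeta_0,\mu\zeta')$, with uniform bounds. Its kernel satisfies $|\partial^{\bj}K|\ls\mu^{-d-2-|\bj|}\br y_\mu^{-M}$ for all $M$. Say that a symbol $m$ has \emph{order} $\beta>0$ if
$$
|\partial^{\bj}m(\zeta)|\le C_{\bj,M}[\zeta]^{\beta-|\bj|}(1+\mu[\zeta])^{-M}\qquad\text{for all }\bj,M .
$$
Its dyadic piece at frequency $1/s$, $\mu\le s\le1$, is $s^{-\beta}$ times a symbol that is regular at scale $s$. We include all higher frequencies in the piece $s\asymp\mu$. Summing over $s$ gives
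\begin{equation}\label{order}
|\partial^{\bj}K(y)|\ls\mu^{-d-2-\beta-|\bj|}\br y_\mu^{-d-2-\beta}.
\end{equation}
All pieces except the one with $s\asymp1$ have mean zero. So, if $\beta>\gamma$, then also $|Ku(t,x)|\ls\mu^{\gamma-\beta}(1+|t|)\|u\|_*$.

We have $\mu/2\le\max(\eps,\bar\mu)\le\mu$. Hence in each product below either the factor $\rho$ or the factor at scale $\bar\mu$ provides rapid decay beyond the frequency $1/\mu$.

(i) We have $\dot{\mathsf C}_\mu=4\Gamma(\nu)^{-1}\mu\bar\mu^{4\nu-1}e^{-\bar\mu^4\cA}$. The kernel $\mu\partial_\mu G^{<\bar\mu}$ is supported in $\bar\mu^2\le t\le2\bar\mu^2$, and its symbol is $\mu\bar\mu$ times one that is regular at scale $\bar\mu$. So $\mu^{-4\nu}\rho\dot{\mathsf C}_\mu$, $\mu^{-4\nu}\dot C_\mu$ and $\mu^{-2}\dot G_\mu$ are regular. Since $4\nu-d-2=2h$, this gives the upper bounds. For the lower bound, the symbol of $\dot C_\mu$ is nonnegative, and it is $\gtrsim\mu^{4\nu}$ when $|\zeta_0|^{1/2}+|\zeta'|$ is below a small multiple of $1/\mu$. For $s\ge1$ use $\cA\ge1$.

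(ii) The second component of $\J$ contains the factor $\cA^{\nu-1}\cL$, of degree $4\nu-2=d+2h$. The entries of $\mu^{-4\nu}\J\dot{\mathsf C}_\mu$ and $\mu^{-4\nu}\J\dot{\mathsf C}_\mu\J^*$ are therefore regular, or of order $d+2h$, or of order $2(d+2h)$. We apply \eqref{order}.

Next, $\Lambda_s=\Gamma(\nu)^{-1}\int_{s^4\cA}^\infty\tau^{\nu-1}e^{-\tau}d\tau$. Thus $\rho\rho^*\cA^{\nu-1}\Lambda_{\bar\mu}$ is regular if $\nu=1$, and has order $4(\nu-1)$ if $\nu>1$. In both cases its kernel has size $\mu^{-2d-2h}$.

We split the middle entry of $\K'_\mu$ smoothly at the frequency $1/\mu$. At low frequencies, $G(1-\Lambda_{\bar\mu})=\cL^*\cA^{\nu-1}\mathsf C^{<\bar\mu}$ is $\mu^{4\nu}$ times a symbol of order $4\nu-2$, and $G^{<\bar\mu}$ is $\mu^2$ times a regular one. At high frequencies we write the entry as $\rho^2G\bigl(\cL(G-G^{<\bar\mu})-\Lambda_{\bar\mu}\bigr)$. Here $\cL(G-G^{<s})=-s^{-2}\chi'(t/s^2)G$ is regular at scale $s$, so this part is $\mu^2$ times a regular symbol. All three parts have size $\mu^{-d}$.

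(iii) The symbols of $\partial^{\bj}\rho\Lambda_{\bar\mu}$, $1\le|\bj|\le2$, and of $\rho^*\cA^{\nu-1}\cL\Lambda_{\bar\mu}$ have orders $|\bj|$ and $d+2h$. Both exceed $\gamma$, so the bound following \eqref{order} applies.

The last assertion follows by dominated convergence in the Fourier variable.
\end{proof}

\begin{lemma}\label{L:gauss}
The following hold.
\begin{enumerate}
\item[\rm(i)] $\|X\|_*$ has all moments, and $\|X-X^{>s}\|_{E_T}\to0$ in probability as $s\to0$.
\item[\rm(ii)] For every $\kappa>0$, the moments of $\sup_{\eps\le\mu\le1}\mu^\kappa\br{X_\mu}_\mu$ are bounded uniformly in $\eps$.
\item[\rm(iii)] The moments of $|Y^{r,\mu}|_{r,4}$ are bounded uniformly in $\eps\le r\le1$ and $r\le\mu\le\infty$.
\item[\rm(iv)] Let $\mu_0>0$. As $\eps\to0$, the fields $X_\mu$, $\J X_\mu$ and their derivatives, divided by $1+|t|$, converge uniformly in $z\in\M$ and $\mu\in[\mu_0,1]$, in $L_m(\Omega)$ for every finite $m$.
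\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathsf Z$ be a centered stationary Gaussian field with $\Var\partial^{\bj}\mathsf Z\le C_{\bj}A^2\mu^{-2|\bj|}$ for all $\bj$. By the Sobolev embedding, its supremum over a box of side $\mu$ has $L_m$ norm $O(A)$. Summing $m$th powers over the boxes, we get for $m>d+2$
\begin{equation}\label{sup}
\Bigl\|\sup_y\frac{|\mathsf Z(y)|}{\br y_\mu}\Bigr\|_{L_m}\le C_mA,\qquad\Bigl\|\sup_{t,x}\frac{|\mathsf Z(t,x)|}{1+|t|}\Bigr\|_{L_m}\le C_mA\mu^{-(d+2)/m}.
\end{equation}
For (i), apply the second bound, with $m$ large, to $X^{>1}$, to the dyadic pieces $X^{>s}-X^{>2s}$ (with $A=s^h$), and to their derivatives.

By Lemma~\ref{L:kernels}(i), $\Var\partial^{\bj}\mathsf X^{r,\mu}\ls\int_r^\infty s^{2h-2|\bj|}ds/s\ls r^{2h-2|\bj|}$ for $|\bj|\ge1$. The first bound in \eqref{sup}, followed by integration from the origin, gives (iii).

The first component of $\J X_\mu$ is $\mathsf X^{\mu,\infty}$. The second has covariance $\rho\rho^*\cA^{\nu-1}\Lambda_{\bar\mu}$, which is estimated in Lemma~\ref{L:kernels}(ii). Hence $\|\br{X_\mu}_\mu\|_{L_m}\le C_m\mu^{-(d+2)/m}$. For $r\in[\mu,2\mu]$ we have $|X_r|_r\asymp|X_r|_\mu$, and the latter is a submartingale. Doob's inequality and summation over dyadic $\mu$ give (ii).

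Finally, by \eqref{sup} and Kolmogorov's criterion, $X^{>s}$ and $\cA^{\nu-1}\cL X^{>s}$ are continuous in $s\in[\mu_0/2,1]$ in all the weighted norms in (iv), and the suprema of these norms have all moments. This gives (iv).
\end{proof}

\end{document}
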